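\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Ycal}{\mathcal{Y}}
\newcommand{\Po}{\mathcal{P}_\xi}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\Sbar}{\overline{\Sigma}}
\DeclareMathOperator{\EK}{EK}
\DeclareMathOperator{\Reg}{Reg}
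\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Meas}{Meas}

\title[Non-vanishing of Dirichlet twists]{Non-vanishing of Dirichlet twists of Hecke $L$-functions via the Poincar\'e bundle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Averaging methods produce Dirichlet twists with non-zero central value for $L$-functions of degree at most four. We prove that such twists exist for every algebraic Hecke character of odd weight of a number field of any degree, simultaneously for any finite set of them. This includes all abelian varieties with complex multiplication over number fields. The first part of the paper uses the Poincar\'e bundle to prove a refined class number formula modulo $p$ for critical Hecke $L$-values. The second part constructs abelian extensions of $\QQ$ for which the regulator in this formula is non-zero.
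\end{abstract}

\maketitle

\section{Introduction}
Let $\psi$ be an algebraic Hecke character of weight $w$ of a number field $L$, and let $\chi$ be a Dirichlet character. We write $\psi\chi$ for $\psi\cdot(\chi\circ N_{L/\QQ})$. Up to finitely many Euler factors,
\[
 L(\psi\chi,s)=\sum_{\mathfrak a}\frac{\psi(\mathfrak a)\chi(N\mathfrak a)}{N\mathfrak a^{s}},
\]
and the centre of the functional equation is $s=\frac{w+1}{2}$. If $w$ is odd, the centre is a critical integer. The basic example, with $w=1$, comes from an abelian variety with complex multiplication. The central value may be zero, and it is a classical problem to remove this zero by a suitable choice of $\chi$.

As an Euler product over $\QQ$, the function $L(\psi,s)$ has degree $[L:\QQ]$. For cusp forms on $GL_N$ over $\QQ$, non-vanishing twists were found by Shimura and Rohrlich for $N=2$ \cite{Shi,Roh84,Roh89}, by Luo for $N=3$ \cite{Luo}, and by Radziwi\l\l{} and Yang for $N=4$ \cite{RY}. For $N\geq5$ the conductor of the twist grows too quickly, and averaging only gives results away from the centre \cite{BR,Luo}. The known $p$-adic methods do not depend on the degree, but they start from a value which is already known to be non-zero. This is a non-central critical value in the work of Dimitrov, Januszewski and Raghuram \cite{DJR}, and a central value in the work of Kriz, Nordentoft and Fischer \cite{KN,FN}. An abelian variety has no non-central critical value. The theorems of Hida and Hsieh \cite{Hid,Hsi} hold in any degree, but they concern anticyclotomic characters of a CM field rather than characters of $\QQ$. To our knowledge, the existence of even one non-vanishing Dirichlet twist was open for a general abelian variety with complex multiplication.

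Our starting point is the description of Eisenstein--Kronecker series by the Kronecker section of the Poincar\'e bundle, due to Bannai and Kobayashi \cite{BK} and Sprang \cite{Spr}. Kings and Sprang \cite{KS} extended it to higher dimension by means of equivariant coherent cohomology. They deduced the integrality and the $p$-adic interpolation of critical Hecke $L$-values of totally imaginary fields. We show that the same geometry can be used to prove that these values are non-zero.

\begin{thm*}
Let $\psi_1,\dots,\psi_r$ be algebraic Hecke characters of arbitrary number fields, of odd weights $w_1,\dots,w_r$. There are infinitely many primitive Dirichlet characters $\chi$, of prescribed parity and of conductor prime to a prescribed integer, such that
\[
 L\Big(\psi_i\chi,\frac{w_i+1}{2}\Big)\neq0\qquad\text{for } i=1,\dots,r.
\]
\end{thm*}

There is no condition on the fields, the conductors, the infinity types or the root numbers. Theorem~\ref{thm_main} gives the same statement for Artin twists and for abelian varieties which acquire complex multiplication over $\overline\QQ$, for example the Jacobians of all Fermat curves.

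The proof has two parts. In the first part we assume that $\psi$ is congruent to $1$ modulo a prime above $p$. We collect the values $L_S(\psi\chi,0)$, for the characters $\chi$ of a finite abelian $p$-group $G$, into an integral element $\Theta$ of the group ring. Its reduction modulo $p$ has a trivial zero of high order, and we compute the leading term.

\begin{thm*}
Let $I$ be the augmentation ideal of $\overline{\FF}_p[G]$. Under the hypotheses of Section~\ref{sec_setup}, the reduction of $\Theta$ lies in $I^{|S|-1}$. Its class modulo $I^{|S|}$ is a regulator of $S$-units, multiplied by a non-zero constant.
\end{thm*}

The precise statement is Theorem~\ref{thm_cnf}. It is a relative of the refined class number formulas conjectured by Gross \cite{Gro} and Darmon \cite{Dar}. We construct $\Theta$ by a variant of the method of \cite{KS}. We give this construction in full, because $p$ will be ramified in $L$ and the exact integral normalization matters. The cocycles which detect the trivial zero are those of Spie\ss{} and Dasgupta \cite{Spi,DS}. The leading term comes from the pole of the Kronecker class at the origin. This is a local class on the formal group, which we compute in the appendix. That computation is a counterpart modulo $p$ of the residue formula of Colmez \cite{Col}.

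In the second part we first twist $\psi$ by a Dirichlet character of order prime to $p$, and then enlarge $L$ so that the twist becomes trivial modulo $p$. We use Chebotarev's theorem to find an abelian $p$-extension of $\QQ$ with non-zero regulator. This step is in the spirit of the use of auxiliary primes by Mazur and Rubin \cite{MR}. The difficulty is that all primes of $L$ above a rational prime must be used at once, and their mutual residue symbols are not controlled by Chebotarev's theorem. We arrange that these symbols only enter to second order.

The characters we obtain have composite order. We do not prove non-vanishing for twists of a fixed order, nor the analogue of Rohrlich's theorem on cyclotomic towers for $\psi$ itself. The latter does follow after one auxiliary twist, see Corollary~\ref{cor_tower}.

\part{A refined class number formula via the Poincar\'e bundle}
We fix an odd prime $p$ and an isomorphism $\CC\cong\CC_p$, so that every complex embedding of a number field induces a place above $p$. We write $R\subset\CC_p$ for the ring of integers of a sufficiently large finite extension of the completed maximal unramified extension of $\QQ_p$. Its maximal ideal is $\mm$ and its residue field is $\FF=\overline\FF_p$. The symbol $C_c$ denotes locally constant functions with compact support.

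\section{Hecke characters and regulators}\label{sec_setup}
Let $L$ be a number field of degree $2n$ with a CM type $\Sigma$ lifted from a CM subfield. Let $\Sigma_p$ and $\Sbar_p$ be the sets of places induced by $\Sigma$ and by its complement $\Sbar$. Let $\psi$ be an algebraic Hecke character which is critical of type $\Sigma$. This means that there are $\alpha\in\ZZ_{\geq1}^{\Sigma}$ and $\beta\in\ZZ_{\geq0}^{\Sbar}$ with
\[
 \psi((\lambda))=\lambda^{\beta-\alpha}:=\prod_{\tau\in\Sbar}\tau(\lambda)^{\beta_\tau}\prod_{\sigma\in\Sigma}\sigma(\lambda)^{-\alpha_\sigma}
\]
for all $\lambda$ congruent to $1$ modulo the conductor. In general, the weight of an algebraic Hecke character is the sum of its exponents at two conjugate embeddings. Every character of weight $-1$ is critical for a unique $\Sigma$, and its centre is $s=0$.

Let $\hat\psi\colon\mathbb A_L^\times/L^\times\to R^\times$ be the $p$-adic avatar of $\psi$. It sends a uniformizer at an unramified place $v\nmid p$ to $\psi(v)$. Near $1\in(L\otimes\QQ_p)^\times$ it is given by $x\mapsto x^{\alpha-\beta}$. This formula holds on all of $\Ocal_v^\times$ if $\psi$ is unramified at $v\mid p$.

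We fix a prime $\cc$ of $L$, a set $S$ of $s$ finite places, and a continuous homomorphism $\rec\colon\mathbb A_L^\times/L^\times\to G$ to a finite abelian $p$-group, with local components $\rec_v$. We assume:
\begin{enumerate}[label=(A\arabic*)]
\item $\Sigma$ is ordinary, i.e.\ $\Sigma_p\cap\Sbar_p=\emptyset$, and $\mu_p\not\subset L_w$ for all $w\in\Sigma_p$.
\item $\hat\psi\equiv1\pmod\mm$.
\item $N\cc\not\equiv0,1\pmod p$, and $\cc$ is prime to the number of roots of unity in $L$.
\item $S$ contains $\Sbar_p$, is disjoint from $\Sigma_p\cup\{\cc\}$, and generates the ray class group modulo $\cc$. Both $\psi$ and $\rec$ are unramified outside $S$.
\end{enumerate}
Put $L_S=\prod_{v\in S}L_v$, $\Ocal_S=\prod_{v\in S}\Ocal_v$ and $\Ocal_\Sigma=\prod_{w\in\Sigma_p}\Ocal_w$. By (A4), the ring $\Ocal_{L,S}$ of $S$-integers is principal and $\Ocal_{L,S}^\times\to(\Ocal_L/\cc)^\times$ is surjective. By (A3), the kernel $U$ of this map is free of rank $n+s-1$ and has index prime to $p$. We set
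\[
 U^+=U\cap\Ocal_L,\qquad \Gamma=U\cap\Ocal_L^\times\cong\ZZ^{n-1},
\]
and fix generators $[U]$ and $[\Gamma]$ of the top homology groups. The monoid $U^+$ generates $U$. Let $I\subset\FF[G]$ be the augmentation ideal.

\begin{defin}\label{def_reg}
Choose a place $v_0\in S$, a basis $u_1,\dots,u_{n+s-1}$ of $\Ocal_{L,S}^\times\otimes\Fp=U\otimes\Fp$, and a basis $l_1,\dots,l_n$ of $\Hom(\Ocal_\Sigma^\times,\Fp)$. The \emph{regulator} $\Reg\in I^{s-1}/I^s$ is the determinant of the matrix with rows
\[
 \big(l_i(u_j)\big)_j\quad(1\leq i\leq n),\qquad\big(\rec_v(u_j)-1\big)_j\quad(v\in S\setminus\{v_0\}).
\]
By the reciprocity law, it is independent of the choices up to $\Fp^\times$.
\end{defin}

\begin{thm}\label{thm_cnf}
There are $\Theta\in R[G]$ and $C\in\CC$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every character $\chi$ of $G$,
\[
 \chi(\Theta)=C\cdot\big(N\cc\cdot\psi\chi(\cc)-1\big)\cdot L_S(\psi\chi,0),
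\]
where the subscript indicates that the Euler factors at $S$ are removed.
\item The reduction $\overline\Theta\in\FF[G]$ lies in $I^{s-1}$, and its class in $I^{s-1}/I^s$ lies in $\FF^\times\cdot\Reg$.
\end{enumerate}
\end{thm}

We prove (a) in Section~\ref{sec_kron} and (b) in Section~\ref{sec_lead}. The constant $C$ contains the periods. We will never need its value.

\section{The Kronecker class}\label{sec_kron}
By the theory of complex multiplication, there is an abelian scheme $\Acal/R$ with an action of $\Ocal_L$ such that $\Acal(\CC)=\CC^\Sigma/\Ocal_L$. Let $e$ be its zero section and $\hat\Acal$ its formal group. An element of $\Ocal_L$ prime to $\Sigma_p$ acts as an \'etale isogeny. Hence $L_S/\Ocal_S=\Ocal_{L,S}/\Ocal_L$ is a group of pairwise disjoint sections of $\Acal$. We call them the \emph{$S$-torsion sections}.

\subsection{Definition of the class}
Choose a non-trivial additive character $\xi$ of $\Ocal_L/\cc=\Ocal_{L,S}/\cc$, and an element $\gamma\in\cc$ prime to $S\cup\Sigma_p$. Let $\Po\subset[\gamma]_*\Ocal_\Acal$ be the summand on which $\ker[\gamma]\cong\Ocal_L/\gamma$ acts through $\xi$. This is the fibre of the Poincar\'e bundle at a torsion section of $\Acal^\vee$ which does not meet the zero section. Therefore
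\begin{equation}\label{eq_acyclic}
 R\Gamma(\Acal,\Po)=0,
\end{equation}
and the same holds after any base change. Pullback by $U^+$ preserves $\Po$ and commutes with evaluation at the origin, $e^*\Po\to R$.

We trivialize $\Po$ on the formal neighbourhood of an $S$-torsion section $x$ by means of the unique $S$-torsion section in $[\gamma]^{-1}(x)$. These trivializations are compatible with $U^+$. Over $\CC$, the sections of $\Po$ are the functions with $F(z+\lambda)=\xi(\lambda)F(z)$ for $\lambda\in\Ocal_L$. The trivializing section at $x$ is the constant $\xi(\lambda)$ near each representative $\lambda\in\Ocal_{L,S}$ of $x$.

Let $\Fcal$ be a $\Gamma$-equivariant vector bundle which is an iterated extension of copies of $\Po$, with a $\Gamma$-invariant map $e^*\Fcal\to R$. Let $Z$ be a finite $\Gamma$-stable set of non-zero $S$-torsion sections. Local cohomology along $Z$ is concentrated in degree $n$. By \eqref{eq_acyclic}, the boundary map in equivariant cohomology is an isomorphism
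\begin{equation}\label{eq_boundary}
 H^{n-1}_\Gamma(\Acal\setminus Z,\Fcal)\xrightarrow{\ \sim\ }H^n_Z(\Acal,\Fcal)^\Gamma .
\end{equation}

\begin{defin}
The \emph{Kronecker class} with principal part $b\in H^n_Z(\Acal,\Fcal)^\Gamma$ is the preimage of $b$ under \eqref{eq_boundary}. Its value at the origin is a class in $H^{n-1}(\Gamma,R)$. We write $\EK(b)\in R$ for the value of this class on $[\Gamma]$.
\end{defin}

For $n=1$, $\Fcal=\Po$ and a single simple pole, this class is a translate of the Kronecker section, restricted to a torsion point of the dual curve as in \cite[\S5]{Spr}. By the uniqueness in \eqref{eq_boundary}, the map $\EK$ is functorial in $\Fcal$, and it commutes with base change and with analytification.

\subsection{A vectorial extension}
The exponent $\beta$ is handled by the following extension. For $\lambda\in L_S$ put $\bar\lambda=(\tau(\lambda))_{\tau\in\Sbar}$. This makes sense because $\Sbar_p\subset S$.

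\begin{lem}\label{lem_ext}
There is an $\Ocal_L$-linear extension $0\to\mathbb G_a^{\Sbar}\to\Acal^\natural\to\Acal\to0$ over $R$, with an $\Ocal_L$-linear splitting over $\hat\Acal$, and an $\Ocal_L$-linear map $\iota\colon L_S\to\Acal^\natural(R)$ which lifts the $S$-torsion sections and satisfies $\iota(\lambda)=\bar\lambda$ for $\lambda\in\Ocal_S$. For some $c\in\CC^{\Sbar}$ we have
\[
 \Acal^\natural(\CC)=(\CC^\Sigma\oplus\CC^{\Sbar})/\{(\lambda,-c\bar\lambda):\lambda\in\Ocal_L\}.
\]
In these coordinates the splitting is $z\mapsto(z,0)$, and $\iota(\lambda)=(\lambda,\bar\lambda-c\bar\lambda)$ for $\lambda\in\Ocal_{L,S}$.
\end{lem}

\begin{proof}
For $j\geq1$ choose $u\in U^+$ with $\bar u\equiv0\pmod{p^j}$. Over $R/p^j$, push out the sequence
\[
 0\to\Ocal_L/u\to\Acal\xrightarrow{[u]}\Acal\to0
\]
along $\lambda\mapsto\bar\lambda$. The resulting extensions are independent of $u$ and compatible in $j$. Grothendieck's existence theorem, applied to their sheaves of affine linear functions, gives $\Acal^\natural$ with its group law and its action of $\Ocal_L$. Modulo $p^j$, we define $\iota(\lambda)$ as the image of the torsion section $u^{-1}\lambda$ of the middle term. We define the splitting in the same way, using that $[u]$ is an automorphism of $\hat\Acal$.

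Over $\CC$, the Lie algebra of $\Acal^\natural$ is the sum of the eigenspaces for $\Sigma$ and for $\Sbar$. The period lattice is an $\Ocal_L$-module which projects isomorphically to $\Ocal_L$, so it has the stated form. The splitting is determined by its derivative, which is $\Ocal_L$-linear. Finally, $\iota(\lambda)-(0,\bar\lambda)$ is a torsion point above $\lambda$, and $(\lambda,-c\bar\lambda)$ is the only such point.
\end{proof}

Let $\Vcal$ be the sheaf on $\Acal$ of functions on $\Acal^\natural$ of degree at most $\sum_\tau\beta_\tau$ along the fibres. It contains $\Ocal_\Acal$ and is an iterated extension of copies of $\Ocal_\Acal$. We take $\Fcal=\Vcal\otimes\Po$, with evaluation at the origin of $\Acal^\natural$.

\subsection{The element \texorpdfstring{$\Theta$}{Theta}}
Since $\Sigma$ is ordinary, $\hat\Acal$ is a formal torus. Its character group $X$ is free of rank one over $\Ocal_\Sigma$, and we identify $X$ with $\Ocal_\Sigma$. By the Amice transform, the functions on $\hat\Acal$ are the measures on $X$, so that
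\[
 \Omega^n(\hat\Acal)=R[[X]]\otimes\textstyle\bigwedge^nX .
\]
The residue pairing identifies $H:=H^n_e(\Acal,\Ocal_\Acal)$ with the module of linear forms on $\Omega^n(\hat\Acal)$ which depend only on a finite jet. Fix a generator of $\bigwedge^nX$, and let $h\in H$ be integration of the polynomial
\[
 x^{\alpha-1}=\prod_{\sigma\in\Sigma}\sigma(x)^{\alpha_\sigma-1}.
\]
Multiplication of measures by $\sigma(x)$ is an invariant derivation in the $\sigma$-eigenspace of the Lie algebra. So over $\CC$, the element $h$ is a multiple of the class of the \v Cech cocycle $z^{-\alpha}$. In particular $u^*h=u^{-\alpha}h$ for $u\in U^+$.

Let $\varphi\colon L_S^\times\to R[G]^\times$ be the restriction of $(\hat\psi\cdot\rec)^{-1}$. The function $\varphi(\lambda)\lambda^{-\beta}$ is locally constant. If $(\lambda)^S$ denotes the part of $(\lambda)$ prime to $S$, the product formula gives
\begin{equation}\label{eq_phi}
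 \varphi(\lambda)\lambda^{-\alpha}=(\psi\cdot\rec)\big((\lambda)^S\big)\qquad(\lambda\in L^\times).
\end{equation}
In particular $\varphi(u)=u^\alpha$ for $u\in U$.

Let $D\subset L_S^\times$ be the union of a set of $\Ocal_S^\times$-cosets which represents the finite group $L_S^\times/U\Ocal_S^\times$. We choose these cosets with negative valuation at all places of $S$, and so negative that both $D$ and the function $\varphi(\lambda)\lambda^{-\beta}$ on $D$ are invariant under translation by $\Ocal_S$. Put $Z=D/\Ocal_S$.

Let $x\in Z$ have the representative $\lambda\in D$. The point $\iota(\lambda)$ and the splitting over $\hat\Acal$ give fibre coordinates $(v_\tau)$ on $\Acal^\natural$ over the formal neighbourhood of $x$. Define
\begin{equation}\label{eq_P}
 P_x=\varphi(\lambda)\lambda^{-\beta}(\bar\lambda+v)^\beta=\varphi(\lambda)\prod_{\tau\in\Sbar}\Big(1+\frac{v_\tau}{\tau(\lambda)}\Big)^{\beta_\tau}.
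\end{equation}
The first expression shows that $P_x$ does not depend on $\lambda$. Since $\tau(\lambda)^{-1}\in\mm$, the second shows that $P_x$ has coefficients in $R[G]$ and that
\begin{equation}\label{eq_cong}
 P_x\equiv\varphi(\lambda)\pmod\mm .
\end{equation}
A unit $\varepsilon\in\Gamma$ multiplies the family $(P_x)$ by $\varphi(\varepsilon)=\varepsilon^\alpha$ and multiplies $h$ by $\varepsilon^{-\alpha}$. So the element
\[
 b=(P_x\cdot h)_{x\in Z}\in H^n_Z(\Acal,\Fcal)\otimes_RR[G]
\]
is $\Gamma$-invariant.

\begin{defin}
We put $\Theta=\EK(b)\in R[G]$.
\end{defin}

\subsection{The comparison with \texorpdfstring{$L$}{L}-values}
\begin{proof}[Proof of Theorem~\ref{thm_cnf}(a)]
We apply $\chi$, so that $\varphi$ takes complex values, and we write down a representative of the Kronecker class.

Let $\Ycal=\{y\in\RR_{>0}^\Sigma:\prod y_\sigma=1\}$. The group $\Gamma$ acts on $\Ycal$ by $y_\sigma\mapsto|\sigma(\varepsilon)|^{-2}y_\sigma$, freely, properly and with compact quotient. Equivariant cohomology on $\Acal(\CC)\setminus Z$ is therefore computed by the invariant smooth forms in $dy$ and $d\bar z$ on $\Ycal\times(\Acal(\CC)\setminus Z)$, with the differential $d=d_\Ycal+\bar\partial$.

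Number the elements of $\Sigma$ from $1$ to $n$. Choose smooth functions $\rho_1,\dots,\rho_n\geq0$ on $\RR_{\geq0}^n\setminus\{0\}$, homogeneous of degree zero and with sum $1$, such that $\rho_i$ vanishes near the $i$-th coordinate hyperplane. Evaluate them at the $\Gamma$-invariant point $(y_\sigma|z_\sigma|^2)_\sigma$, and put
\[
 \eta=(n-1)!\,z^{-\alpha}\,d\rho_1\wedge\dots\wedge d\rho_{n-1}.
\]
This form vanishes near each hyperplane $z_\sigma=0$, so it is smooth and closed on $\Ycal\times(\CC^\Sigma\setminus\{0\})$. For fixed $y$ it is, up to sign, the Dolbeault representative of the \v Cech cocycle $z^{-\alpha}$. For fixed $z\in(\CC^\times)^\Sigma$ it has compact support in $\Ycal$. Its integral over $\Ycal$ is $z^{-\alpha}$ for a suitable orientation, because $(\rho_i)$ is a self-map of a simplex which preserves all faces and hence has degree one.

Let $\vartheta$ be a smooth function with compact support on $[0,\infty)$ which equals $1$ near $0$. Put $\eta_t=\vartheta(t^{-1}\sum y_\sigma|z_\sigma|^2)\,\eta$. In the coordinates $(z,z')\in\CC^\Sigma\oplus\CC^{\Sbar}$ of Lemma~\ref{lem_ext}, we have $\bar\lambda+v=z'+c\bar\lambda$ near $z=\lambda$. Consider the locally finite sum
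\[
 E_t=\sum_{\lambda\in\Ocal_{L,S}\cap D}\xi(\lambda)\,\varphi(\lambda)\lambda^{-\beta}\,(z'+c\bar\lambda)^\beta\,\eta_t(y,z-\lambda).
\]
It is a $\Gamma$-invariant form with values in $\Fcal$. Near $z=\lambda$ it differs from $\xi(\lambda)P_x\,\eta(y,z-\lambda)$ by a smooth form.

We now let $t$ tend to infinity. The coefficients of $d\eta_t$ and of $\partial_t\eta_t$ have the form $t^ag(y,z/\sqrt t)$, where $g$ is smooth and compactly supported in $z$, locally uniformly in $y$. The sum runs over finitely many cosets of the lattice $\Ocal_L$. On each coset $\varphi(\lambda)\lambda^{-\beta}$ is constant, and $\xi$ is a non-trivial character of $\Ocal_L$. So the zero frequency does not occur in the Poisson summation formula. It follows that $dE_t$ and $\partial_tE_t$ are $O(t^{-N})$ for every $N$, locally uniformly and with all derivatives. Hence $E=\lim_{t\to\infty}E_t$ exists and is closed, and $E-E_1$ is smooth along $Z$. By the uniqueness in \eqref{eq_boundary}, the Kronecker class is represented by a multiple of $E$, with a factor which depends only on $h$.

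Restrict $E_t$ to $z=z'=0$ and integrate over $\Ycal/\Gamma$. Unfolding gives
\[
 \pm\,c^\beta\sum_{\lambda\in(\Ocal_{L,S}\cap D)/\Gamma}\xi(\lambda)\varphi(\lambda)\lambda^{-\alpha}\,\vartheta_1\big(N_{L/\QQ}(\lambda)^{1/n}/t\big),
\]
where $\vartheta_1$ is again smooth, compactly supported and equal to $1$ near $0$. For each $\Ocal_S^\times$-coset in $D$, the corresponding Dirichlet series $\sum\xi(\lambda)\varphi(\lambda)\lambda^{-\alpha}N(\lambda)^{-s'}$ is a combination of partial Hecke $L$-series of infinity type $\beta-\alpha$. It is entire and has polynomial growth in vertical strips. By Mellin inversion, the contribution of the coset tends to the value of this series at $s'=0$.

On each coset, $N(\lambda)$ is a constant multiple of $N((\lambda)^S)$, and this constant does not affect the value at $s'=0$. By \eqref{eq_phi}, the limit is therefore $\pm c^\beta$ times the value at $s'=0$ of
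\[
 \sum_{\lambda\in(\Ocal_{L,S}\setminus0)/U}\xi(\lambda)\frac{\psi\chi((\lambda)^S)}{N((\lambda)^S)^{s'}}
 =\big(N\cc^{1-s'}\psi\chi(\cc)-1\big)L_S(\psi\chi,s').
\]
For the last equality, sum $\xi$ over the generators modulo $U$ of a fixed ideal of $\Ocal_{L,S}$. The result is $N\cc-1$ if the ideal is divisible by $\cc$, and $-1$ otherwise.
\end{proof}

\section{The leading term modulo \texorpdfstring{$p$}{p}}\label{sec_lead}
In this section we work on the special fibre $A=\Acal\otimes\FF$. We keep the notation $\Po$, $H$, $h$ and $\varphi$ for the reductions. By (A2), we have $\varphi=\prod_{v\in S}\varphi_v$ with $\varphi_v=\rec_v^{-1}$, and both $\varphi$ and $h$ are $U$-invariant. By \eqref{eq_cong}, the reduction of $b$ comes from the subsheaf $\Po\subset\Fcal$. Hence
\begin{equation}\label{eq_red}
 \overline\Theta=\EK(\varphi\mathbf 1_D\otimes h),
\end{equation}
where the right hand side is formed with the line bundle $\Po$ on $A$.

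\subsection{The action of the \texorpdfstring{$S$}{S}-units}
The monoid $U^+$ acts by pullback on the global sections of the Godement resolution of $\Po$. Invert this action, and call the resulting complex of $\FF[U]$-modules $K$. Localization is exact, so $K$ is acyclic. Let $K^\times\subset K^{\mathrm{tors}}\subset K$ be the subcomplexes obtained from the sections supported at finitely many non-zero, respectively arbitrary, $S$-torsion points.

The complexes $K^\times$, $K^{\mathrm{tors}}$ and $K^{\mathrm{tors}}/K^\times$ have cohomology only in degree $n$. Inverting $U^+$ turns finitely supported functions on $L_S/\Ocal_S$ into $C_c(L_S,\FF)$. So their cohomology groups form the exact sequence
\begin{equation}\label{eq_ses}
 0\to C_c(L_S\setminus0,\FF)\otimes H\to C_c(L_S,\FF)\otimes H\to H\to0,
\end{equation}
whose last map is evaluation at $0$. Let $\delta$ be its connecting morphism.

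Evaluation of sections at the origin of $A$ is a $U$-invariant map of complexes $K\to\FF$, and it vanishes on $K^\times$. Since $K$ is acyclic, $K/K^\times\cong K^\times[1]$ in the derived category of $\FF[U]$-modules. The maps $K/K^\times\to\FF$ and $K^{\mathrm{tors}}/K^\times\to\FF$ thus define classes
\[
 \Psi\in\Ext^{n-1}_{\FF[U]}\big(C_c(L_S\setminus0,\FF)\otimes H,\FF\big),\qquad\kappa\in\Ext^n_{\FF[U]}(H,\FF).
\]
The second map is the restriction of the first, so
\begin{equation}\label{eq_pole}
 \Psi\circ\delta=\pm\kappa .
\end{equation}
The Godement resolution is flasque, so its sections modulo those supported on $Z$ compute the cohomology of $A\setminus Z$. Hence \eqref{eq_red} can be written as
\begin{equation}\label{eq_red2}
 \overline\Theta=\pm\big\langle\Psi_*(\varphi\mathbf 1_D\otimes h),[\Gamma]\big\rangle .
\end{equation}

\begin{lem}\label{lem_kappa}
The class $\kappa_*(h)\in H^n(U,\FF)$ lies in $\FF^\times\cdot(l_1\cup\dots\cup l_n)$.
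\end{lem}

\begin{proof}
Let $O'$ be the direct limit of the local ring $\Ocal_{A,0}$ under the maps $u^*$, $u\in U^+$. These maps are \'etale, so $O'$ is a regular local ring with completion $\FF[[X]]$, and $U$ acts on it. The complex $K^{\mathrm{tors}}/K^\times$ comes from the sections supported at the origin. It is therefore a complex of modules over the skew group ring $O'[U]$, and $\kappa$ comes from a class in $\Ext^n_{O'[U]}(H,\FF)$.

By local duality, $\Ext^j_{O'}(H,\FF)$ vanishes for $j\neq n$. For $j=n$ it is a line, generated by the natural map $H[-n]\to O'\to\FF$. The spectral sequence for the group $U$ shows that $\Ext^n_{O'[U]}(H,\FF)$ is a line generated by $\kappa$.

Appendix~\ref{app} constructs a continuous class
\[
 \kappa_X\in H^n\big(X\rtimes\Ocal_\Sigma^\times,\ \Fp[[X]]\otimes\textstyle\bigwedge^nX\big)
\]
whose restriction to $X$ is non-zero. Represent it by an $n$-fold extension of compact modules, take the continuous dual, and extend scalars to $\FF$. This gives an element of $\Ext^n_{O'[U]}(H,\FF)$. It is non-zero, because discrete $\FF[[X]]$-modules are the same as $O'$-modules supported at the closed point, with the same $\Ext$ groups. So it is a non-zero multiple of $\kappa$.

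The function $x^{\alpha-1}$ modulo $\mm$ is a product of functions $h_w$ on $\Ocal_w$, for $w\in\Sigma_p$. By (A2) we have $x^\alpha\equiv1$ on $\Ocal_w^\times$, so $h_w$ is the inverse of the norm on $\Ocal_w^\times$. If $\alpha_\sigma>1$ for some $\sigma$ inducing $w$, then $h_w$ vanishes on the non-units. Otherwise $h_w=1$. By Proposition~\ref{prop_local}, integration of $h$ sends $\kappa_X$ to a generator of $H^n(\Ocal_\Sigma^\times,\Fp)$. The class $l_1\cup\dots\cup l_n$ is also a generator. Now pull back to $U$.
\end{proof}

\subsection{The proof of the class number formula}
\begin{proof}[Proof of Theorem~\ref{thm_cnf}(b)]
Following \cite{Spi,DS}, we first pass from $\Gamma$ to $U$. For $v\in S$, let $U$ act on $\FF[G]$-valued functions on $L_v$, or on $L_v^\times$, by
\[
 (u\cdot f)(x)=\varphi_v(u)^{-1}f(ux).
\]
Since $\varphi(u)=1$, the tensor product of these actions over $\FF[G]$ is the usual action on functions on $L_S$. Consider the $1$-cocycles
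\[
 \epsilon_v(u)=(u-1)\cdot(\varphi_v\mathbf 1_{\Ocal_v\setminus0})=\varphi_v\cdot(\mathbf 1_{u^{-1}\Ocal_v}-\mathbf 1_{\Ocal_v})\in C_c(L_v^\times,\FF[G]),
\]
and let $\epsilon\in H^s(U,C_c(L_S^\times,\FF[G]))$ be their cup product.

The class $\epsilon$ is obtained from a generator of $H^s(\ZZ^S,C_c(\ZZ^S,\ZZ))\cong\ZZ$, by pulling back along $\ord\colon U\to\ZZ^S$ and applying $f\mapsto\varphi\cdot(f\circ\ord)$. By Poincar\'e duality, the restriction of this generator to the finite index subgroup $U/\Gamma\subset\ZZ^S$ corresponds to the characteristic function of a set of coset representatives. As $U\cong\Gamma\times U/\Gamma$, it follows that $\epsilon\cap[U]$ is, up to sign, the image of $\varphi\mathbf 1_D\otimes[\Gamma]$ in the homology of $U$. So \eqref{eq_red2} becomes
\begin{equation}\label{eq_top}
 \overline\Theta=\pm\big\langle\Psi_*(\epsilon\otimes h),[U]\big\rangle .
\end{equation}

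Only the image of $\epsilon$ with coefficients in $C_c(L_S\setminus0,\FF[G])$ matters here, and $L_S\setminus0$ contains $L_{v_0}^\times\times\prod_{v\neq v_0}L_v$. For $v\neq v_0$ we may therefore replace $\epsilon_v$ by the cocycle
\[
 \zeta_v(u)=\epsilon_v(u)-(u-1)\cdot\mathbf 1_{\Ocal_v},
\]
which is cohomologous to it in $C_c(L_v,\FF[G])$. Since $\varphi_v\equiv1\pmod I$, the function $\zeta_v(u)$ takes values in $I$. Its value at $0$ is $1-\rec_v(u)$. The cocycle $\epsilon_{v_0}\cup\bigcup_{v\neq v_0}\zeta_v$ thus has values in $I^{s-1}$, which proves $\overline\Theta\in I^{s-1}$.

Modulo $I$, the cocycle $\epsilon_{v_0}$ is the coboundary of $\mathbf 1_{\Ocal_{v_0}}$. Hence modulo $I^s$ our cocycle is the coboundary of the cochain $\mathbf 1_{\Ocal_{v_0}}\cup\bigcup_{v\neq v_0}\zeta_v$, which has values in $C_c(L_S,I^{s-1}/I^s)$. Its class is then the image under $\delta$ of the value of this cochain at $0$. By \eqref{eq_pole} and \eqref{eq_top},
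\[
 \overline\Theta\equiv\pm\Big\langle\kappa_*(h)\cup\bigcup_{v\neq v_0}(\rec_v-1),\ [U]\Big\rangle\pmod{I^s}.
\]
By Lemma~\ref{lem_kappa}, this is a non-zero constant times a cup product of $n+s-1$ homomorphisms, evaluated on $[U]$. The latter is the determinant $\Reg$.
\end{proof}

\part{Non-vanishing of Dirichlet twists}

\section{Non-vanishing of the regulator}\label{sec_reg}
Let $F/\QQ$ be a Galois extension which contains $\mu_p$ and whose group $\Delta$ has order prime to $p$. Let $r<p$, and let $L_i=F^{\Delta_i}$, for $1\leq i\leq r$, be subfields with ordinary CM types $\Sigma_i$. We assume:
\begin{enumerate}[label=(B\arabic*)]
\item No completion of any $L_i$ at a place above $p$ contains $\mu_p$.
\item No compositum $L_i\cdot g(L_j)$, with $g\in\Delta$, contains $\mu_p$.
\end{enumerate}

\begin{prop}\label{prop_reg}
Let $Q_0$ be a finite set of primes different from $p$, and let $B\geq1$. There are a finite set of primes $Q\supset Q_0$ and a finite abelian $p$-extension $M/\QQ$ with the following properties. No prime in $Q\setminus Q_0$ divides $pB$, and $M$ is unramified outside $Q\setminus Q_0$. If $\Reg_i$ is the regulator of $L_i$ for $G=\Gal(M/\QQ)$ and $S_i=\{v\mid Q\}\cup\Sbar_{i,p}$, then
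\[
 \Reg_1\cdots\Reg_r\neq0\quad\text{in}\quad\textstyle\bigoplus_jI^j/I^{j+1}.
\]
\end{prop}

\subsection{Galois modules}
The algebra $\Fp[\Delta]$ is semisimple. Let $\mathcal C$ be the set of simple modules which have non-zero invariants under some $\Delta_i$. It is closed under duality and contains the trivial module. By Mackey's formula and (B2),
\[
 \Hom_\Delta\big(\Fp[\Delta/\Delta_i],\ \Fp[\Delta/\Delta_j]\otimes\mu_p\big)=0
\]
for all $i$ and $j$. Hence
\begin{equation}\label{eq_disj}
 \mathcal C\cap(\mathcal C\otimes\mu_p)=\emptyset .
\end{equation}
For an $\Fp[\Delta]$-module $V$, let $V'$ be the sum of its isotypic components at the non-trivial members of $\mathcal C$. Then $V^{\Delta_i}=V^\Delta\oplus(V')^{\Delta_i}$.

For a finite set $Q$ of primes different from $p$, let $\Div_Q$ be the $\Fp$-vector space on the places of $F$ above $Q$, and put
\[
 W_Q=\Ocal_F[1/Q]^\times\otimes\Fp,\qquad E=(\Ocal_F\otimes\ZZ_p)^\times\otimes\Fp .
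\]
Let $\loc\colon W_Q\to E$ be the natural map. The $\Delta_i$-invariants of these modules are the corresponding groups for $L_i$. In particular $E^{\Delta_i}=E_{\Sigma_i}\oplus E_{\Sbar_i}$, according to the places above $p$.

We call $\Lambda\in\Hom_\Delta(W_Q',E'\oplus\Div_Q')\otimes\FF$ \emph{transversal} if, for each $i$, it sends no non-zero element of $(W_Q')^{\Delta_i}\otimes\FF$ into $\big((E^\Delta+E_{\Sbar_i})\oplus0\big)\otimes\FF$.

\begin{lem}\label{lem_trans}
The transversal maps form a non-empty Zariski open set.
\end{lem}

\begin{proof}
Openness is clear. Fix an embedding $F\subset\CC$. It determines a complex conjugation $c_\infty\in\Delta$ and a decomposition group $\Delta_p$. As $p\nmid|\Delta|$, the reduction of a $\ZZ_p[\Delta]$-lattice depends only on its rational representation. Dirichlet's unit theorem and $\mu_p\notin\mathcal C$ give
\[
 W_Q'\cong\Fp[\Delta/\langle c_\infty\rangle]'\oplus\Div_Q'.
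\]
The logarithm and the normal basis theorem give $E\cong\mathrm{Ind}_{\Delta_p}^\Delta(\Fp[\Delta_p]\oplus\mu_p)$, compatibly with the decomposition by places. By (B1), the summand induced from $\mu_p$ has no $\Delta_i$-invariants. So $E'=\Fp[\Delta]'$. Moreover $E^{\Delta_i}$ is the space of functions on $\Delta_i\backslash\Delta=\Hom(L_i,\CC)$, the subspace $E^\Delta$ consists of the constants, and $E_{\Sbar_i}$ consists of the functions supported on $\Sbar_i$.

Let $\Lambda$ be the sum of the identity of $\Div_Q'$ and the inclusion $\Fp[\Delta/\langle c_\infty\rangle]'\subset\Fp[\Delta]'$. A function on $\Hom(L_i,\CC)$ which is invariant under complex conjugation and constant on $\Sigma_i$ is constant. If it also lies in $E'$, it is zero. So $\Lambda$ is transversal.
\end{proof}

\subsection{The choice of the primes}
For each prime $q\equiv1\pmod p$ fix a surjection $\ell_q\colon(\ZZ/q\ZZ)^\times\to\Fp$, which we also view as a Galois character. For an $\Fp$-valued Galois character $\ell$ of $\QQ$ and a place $v$ of $F$, we write $\ell^v\colon F_v^\times\to\Fp$ for its composite with the local reciprocity map. Every prime added below is chosen outside the primes already in use, and prime to $pB$.

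Add finitely many primes to $Q_0$ to obtain a set $Q_0^+$ such that $\Ocal_F[1/Q_0^+]$ is principal. Among the new primes include a prime $q_\dagger$ with
\[
 q_\dagger\equiv1\pmod p,\qquad q_\dagger\not\equiv1\pmod{p^2}.
\]
Let $m\geq2$ be a large integer. Write $\ell_\dagger=\ell_{q_\dagger}$, and choose a prime $q_*$, with character $\ell_*=\ell_{q_*}$, such that
\begin{equation}\label{eq_qstar}
 q_*\equiv1\pmod{p^m},\qquad\ell_\dagger(q_*)\neq0,\qquad\ell_*(q)\neq0\ \text{ for }q\in Q_0^+\cup\{p\}.
\end{equation}
It exists by Chebotarev's theorem. Indeed, over $\QQ(\mu_{p^m})$ the Kummer extensions generated by the $q^{1/p}$ and the extension cut out by $\ell_\dagger$ are linearly disjoint of degree $p$.

Put $Q_1=Q_0^+\cup\{q_*\}$, $W=W_{Q_1}$ and $T=E\oplus\Div_{Q_1}$. For $u\in F^\times$ prime to $p$ set
\[
 \Phi_1(u)=\big(\loc u,\ (\ell_*^v(u))_{v\mid Q_1}\big)\in T.
\]

\begin{lem}\label{lem_cheb}
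Let $a\in T'$, and let $f$ be a linear form on $W'$. There are infinitely many primes $q\equiv1\pmod{p^m}$, split completely in $F$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\ell_*(q)\neq0$, and $\ell_q(q')=0$ for all $q'\in Q_1$.
\item There is a prime $\qq=(\pi)$ of $\Ocal_F[1/Q_1]$ above $q$ such that the $T'$-component of $\Phi_1(\pi)$ is $a$, and $\ell_q^\qq|_{W'}\in\Fp^\times\cdot f$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $J=E\oplus\bigoplus_{v\mid Q_1}F_v^\times\otimes\Fp$. Since $\Ocal_F[1/Q_1]$ is principal, $J/W$ is the Galois group of the maximal abelian extension of $F$ of exponent $p$ unramified outside $Q_1\cup\{p\}$. The Frobenius element of a prime $(\pi)$ is the class of $\pi^{-1}$. The map $\Phi_1$ factors through an equivariant map $J\to T$. This map is surjective, by \eqref{eq_qstar} and because $\ell_*$ is ramified at $q_*$. Lift $a$ to $\tilde a\in J'$.

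Consider three abelian $p$-extensions of $F$, each Galois over $\QQ$:
\begin{enumerate}[label=(\roman*)]
\item the compositum of $F(\mu_{p^m})$ and the field cut out by $\ell_*$;
\item the class field with group $J'/W'$;
\item the Kummer extension with group $\Hom(W^\Delta\oplus W',\mu_p)$.
\end{enumerate}
The simple constituents of the first Galois group are trivial. Those of the second are non-trivial members of $\mathcal C$, and those of the third lie in $\mathcal C\otimes\mu_p$. By \eqref{eq_disj}, the three extensions are linearly disjoint.

Choose a prime $\qq$ of degree one with the following Frobenius element. In (i) it is trivial on $\mu_{p^m}$ and has non-zero image under $\ell_*$. In (ii) it is the class of $-\tilde a$. In (iii) it is trivial on $W^\Delta$ and is given by $f$ on $W'$, for some identification $\mu_p\cong\Fp$. The group $W^\Delta$ has the basis $Q_1$, so (a) holds. Property (b) holds after multiplying a generator of $\qq$ by a unit of $\Ocal_F[1/Q_1]$.
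\end{proof}

The maps
\[
 \Lambda_{a,f}(u)=\sum_{g\in\Delta}f(g^{-1}u)\,g a
\]
are the averages of the linear maps of rank at most one, so they span $\Hom_\Delta(W',T')$. Choose pairs $(a_j,f_j)$, for $1\leq j\leq k$, which give a basis. Let $q_j$, $\qq_j$ and $\pi_j$ be as in Lemma~\ref{lem_cheb}, and write $\ell_j=\ell_{q_j}$.

We put $Q=Q_1\cup\{q_1,\dots,q_k\}$. Let $M$ be the compositum of the cyclic field of degree $p$ and conductor $q_\dagger$ with the cyclic fields of degree $p^m$ and conductors $q_*,q_1,\dots,q_k$. The dimensions of $W$ and $T$ are at most $|\Delta|(|Q_1|+1)$. So $|Q|$ is bounded independently of $m$, and we may assume that
\begin{equation}\label{eq_m}
 p^m>r\,|\Delta|\,(|Q|+1).
\end{equation}

\subsection{The computation of the regulator}
\begin{proof}[Proof of Proposition~\ref{prop_reg}]
We have
\begin{equation}\label{eq_gr}
 \textstyle\bigoplus_jI^j/I^{j+1}=\FF[t_\dagger,t_*,t_1,\dots,t_k]\big/\big(t_\dagger^p,t_*^{p^m},t_1^{p^m},\dots,t_k^{p^m}\big),
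\end{equation}
where the map $G\to I/I^2$ is $\ell=t_\dagger\ell_\dagger+t_*\ell_*+\sum t_j\ell_j$. We work over the polynomial ring. By the reciprocity law, the equivariant map
\[
 \Phi(u)=\big(\loc u,\ (\ell^v(u))_{v\mid Q}\big)
\]
sends $W_Q$ to $E\oplus\Div_Q^0$, where $\Div^0_Q$ consists of the vectors with coordinate sum zero. Let $R_i$ be the determinant of the induced map
\begin{equation}\label{eq_Ri}
 W_Q^{\Delta_i}\to E_{\Sigma_i}\oplus(\Div_Q^0)^{\Delta_i}.
\end{equation}

In Definition~\ref{def_reg} take $v_0\mid Q$. The row of a place $v\in\Sbar_{i,p}$ is $\ell(p)\cdot\ord_v$ times the residue degree of $v$. All local degrees are prime to $p$, and so is the class number of $\Ocal_{L_i}[1/Q]$. Hence $\Reg_i$ is a non-zero constant times the image of
\[
 \ell(p)^{|\Sbar_{i,p}|}\cdot R_i .
\]
The coefficient of $t_*$ in $\ell(p)$ is non-zero by \eqref{eq_qstar}. We will show that $t_\dagger$ divides $R_i$ exactly once. The product of these polynomials then has a non-zero coefficient at $t_\dagger^r$, and by \eqref{eq_m} its degree is less than $p^m$. Since $r<p$, it is non-zero in \eqref{eq_gr}.

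\emph{The invariant part.} The space $W_Q^\Delta$ has the basis $Q$, and $E^\Delta=\ZZ_p^\times\otimes\Fp$ is a line. Let $d_q=\sum_{v\mid q}[F_v:\QQ_q]\,v$. These elements form a basis of $\Div_Q^\Delta$. We have $\loc q_*=0$ and $\ell_j(q_*)=0$ for all $j$, so
\[
 \Phi(q_*)=t_\dagger\cdot\big(0,\ \ell_\dagger(q_*)(d_{q_*}-d_{q_\dagger})\big).
\]
Let $\tilde\Phi$ be the map on $W_Q^\Delta\oplus W_Q'$ obtained by dividing this column by $t_\dagger$. It remains to find a point with $t_\dagger=0$ at which $\tilde\Phi$ induces an injective map \eqref{eq_Ri}. From now on we put $t_\dagger=0$ and $t_*=1$, and we let $t=(t_1,\dots,t_k)$ vary in $\FF^k$.

At $t=0$ we have
\[
 \tilde\Phi(q)=\big(\loc q,\ \ell_*(q)(d_q-d_{q_*})\big)\qquad(q\in Q\setminus\{q_*\}),
\]
and every $\ell_*(q)$ is non-zero. These columns project to a basis of $(\Div_Q^0)^\Delta$. A combination of $\tilde\Phi(q_\dagger)$ and $\tilde\Phi(q_*)$ equals $(\loc q_\dagger,0)$, which is non-zero by the choice of $q_\dagger$. So
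\begin{equation}\label{eq_inv}
 \tilde\Phi\colon W_Q^\Delta\to E^\Delta\oplus(\Div_Q^0)^\Delta
\end{equation}
is bijective at $t=0$, and hence for generic $t$.

\emph{The remaining part.} We have $W_Q'=W'\oplus\bigoplus_j\Fp[\Delta]'\pi_j$. The $T$-component of $\Phi$ is $\Phi_1$, because the $\ell_j$ are trivial on the decomposition groups at $Q_1$. At a place $v\mid q_j$ we have
\[
 \ell^v=\ell_*(q_j)\ord_v+O(t)\quad\text{on }W_Q,\qquad\ell^v=t_j\ell_j^v\quad\text{on }W.
\]
Therefore, for $t$ in a Zariski neighbourhood of $0$, each $u\in W'$ has a unique completion $\tilde u=u+\sum_jx_j\pi_j\in W_Q'$ with $\ell^v(\tilde u)=0$ for all $v\mid q_1\cdots q_k$. Explicitly,
\[
 x_j=-\frac{t_j}{\ell_*(q_j)}\sum_{g\in\Delta}\ell_j^{\qq_j}(g^{-1}u)\,g+O(t^2).
\]
The unknown residue symbols $\ell_j^v(\pi_{j'})$ only affect the error term. Put $\Lambda_t(u)=\Phi_1(\tilde u)$. By Lemma~\ref{lem_cheb}(b),
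\[
 \Lambda_t=\Lambda_0+\sum_jc_jt_j\Lambda_{a_j,f_j}+O(t^2)\qquad\text{with }c_j\in\Fp^\times .
\]
The rational map $t\mapsto\Lambda_t\in\Hom_\Delta(W',T')\otimes\FF$ has bijective differential at $0$, so it is dominant. By Lemma~\ref{lem_trans}, applied to $Q_1$, there is a point $t$ at which $\Lambda_t$ is defined and transversal, and \eqref{eq_inv} is bijective.

At this point, let $u_0+u'$ lie in the kernel of the map \eqref{eq_Ri} induced by $\tilde\Phi$, with $u_0\in W_Q^\Delta$ and $u'\in(W_Q')^{\Delta_i}$. The $\Div_Q$-components of $\tilde\Phi(u_0)$ and of $\tilde\Phi(u')$ vanish separately. So $u'=\tilde u$ for some $u\in(W')^{\Delta_i}$, and $\Lambda_t(u)$ lies in $(E^\Delta+E_{\Sbar_i})\oplus0$. Transversality gives $u'=0$. Then $\loc u_0\in E^\Delta\cap E_{\Sbar_i}=0$, and \eqref{eq_inv} gives $u_0=0$.
\end{proof}

\section{Proof of the main theorem}
We call a finite-dimensional semisimple complex representation of the Weil group of a number field \emph{of CM type and weight $w$} if its restriction to the Weil group of some finite extension is a sum of algebraic Hecke characters of weight $w$. Examples are algebraic Hecke characters and their Artin twists. The $L$-function of an abelian variety with complex multiplication over $\overline\QQ$ comes from such a representation of weight $1$ \cite{Yos}.

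\begin{thm}\label{thm_main}
Let $V_1,\dots,V_h$ be representations of CM type of odd weights $w_1,\dots,w_h$, and let $B\geq1$. There are infinitely many primitive Dirichlet characters $\chi$ of each parity, with conductor prime to $B$, such that every $L(V_i\otimes\chi,s)$ is holomorphic and non-zero at $s=\frac{w_i+1}{2}$.
\end{thm}

After twisting by powers of the norm we may assume that all weights are $-1$. We need two lemmas. The first is a standard application of Artin's induction theorem.

\begin{lem}\label{lem_descent}
Let $L/K$ be a finite Galois extension. Let $V$ be a semisimple representation of the Weil group of $K$ whose restriction to $L$ is a sum of algebraic Hecke characters $\psi_j$ of weight $-1$. If all $L(\psi_j,0)$ are non-zero, then $L(V,s)$ is holomorphic and non-zero at $s=0$.
\end{lem}

\begin{proof}
Let $K'$ be the fixed field of a cyclic subgroup of $\Gal(L/K)$, and let $\theta$ be a character of this subgroup. By Clifford theory, $V|_{K'}\otimes\theta$ is a sum of representations induced from Hecke characters of odd weight. So its $L$-function is entire. The product of these functions over all $\theta$ is $\prod_jL(\psi_j,s)$, so none of them vanishes at $0$. The trivial character of $\Gal(L/K)$ is a rational combination of characters induced from such $\theta$. Hence the order of $L(V,s)$ at $0$ is zero.
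\end{proof}

\begin{lem}\label{lem_chi0}
Let $L/\QQ$ be a finite Galois extension, let $\psi_1,\dots,\psi_r$ be algebraic Hecke characters of $L$ of weight $-1$, and let $B\geq1$. Let $p\geq5$ split completely in $L$ and be prime to the conductors of the $\psi_i$. There is an odd Dirichlet character $\chi_0$, of prime conductor not dividing $pB$, such that the abelian extensions $L_i/L$ cut out by the reductions of $\hat\psi_i\chi_0$ satisfy {\rm(B1)} and {\rm(B2)}.
\end{lem}

\begin{proof}
Write $\tilde\psi$ for the reduction of $\hat\psi$ modulo $\mm$, and $\omega$ for the cyclotomic character modulo $p$. Let $N$ be a common multiple of the orders of the $\tilde\psi_i$ which is prime to $p$. Let $f$ be a large multiple of $2N$ which is prime to $p$. By Zsigmondy's theorem there is a prime $q_0$ modulo which $p$ has order $f$. Since $q_0>f$, we may assume that $q_0$ is prime to $pB$, to the discriminant of $L$ and to the conductors of the $\psi_i$. Let $\chi_0$ be a character of $(\ZZ/q_0\ZZ)^\times$ whose kernel is the Sylow $p$-subgroup. It is odd, its order is divisible by $f$ and prime to $p$, and $\chi_0(p)$ has order $f$.

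Suppose that (B1) fails. Then $\omega=(\tilde\psi_i\chi_0)^a$ on $L_w^\times=\QQ_p^\times$ for some $w\mid p$ and some integer $a$. On $\ZZ_p^\times$ the character $\tilde\psi_i\chi_0$ is a power of $\omega$. So $a$ is prime to $p-1$, and hence odd. Now evaluate at $p$, where $\omega$ is trivial, and take $N$-th powers. This gives $f\mid aN$, so $a$ is even. This is a contradiction.

Suppose that (B2) fails. Then $\omega=(\tilde\psi_i\chi_0)^a(\tilde\psi'\chi_0)^b$ as characters of $L$, where $\psi'$ is a conjugate of some $\psi_j$. Inertia at $q_0$ shows that the order of $\chi_0$ divides $a+b$. Hence $N\mid a+b$ and $\omega=(\tilde\psi_i/\tilde\psi')^a$. Let $\nu$ be the infinity type of $\psi_i/\psi'$. Inertia at the place induced by an embedding $\sigma$ gives $a\nu_\sigma\equiv\pm1\pmod{p-1}$, with a sign which does not depend on $\sigma$. But $\psi_i/\psi'$ has weight zero, so $\nu_\sigma+\nu_{\bar\sigma}=0$. Thus $p-1$ divides $2$, which contradicts $p\geq5$.
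\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Choose a finite Galois extension $L/\QQ$ over which all the $V_i$ are sums of Hecke characters, and let $\psi_1,\dots,\psi_r$ be the characters which occur. By Lemma~\ref{lem_descent}, it suffices to find $\chi$ with $L(\psi_i\chi,0)\neq0$ for all $i$.

Choose a prime $p>\max(3,r,[L:\QQ])$ which splits completely in $L$ and is prime to the conductors of the $\psi_i$. The CM types of the $\psi_i$ are then ordinary. Take $\chi_0$ and $L_i$ from Lemma~\ref{lem_chi0}, and put
\[
 \psi_i^+=(\psi_i\chi_0)\circ N_{L_i/L}.
\]
This character of $L_i$ is unramified above $p$ and satisfies (A1) and (A2). The Galois closure $F$ of $L_1\cdots L_r(\mu_p)$ is abelian over $L$, of degree prime to $p$. So we are in the situation of Section~\ref{sec_reg}.

As $\mu_p\not\subset L_i$, there is a prime $\cc_i$ of $L_i$ which satisfies (A3) and whose norm is prime to the conductors of all the $\psi_j^+$. Choose a finite set $Q_0$ of primes not dividing $p\prod N\cc_i$ such that each $\psi_i^+$ is unramified outside $Q_0$, and such that the places of $L_i$ above $Q_0$ generate the ray class group modulo $\cc_i$. Apply Proposition~\ref{prop_reg} with $B\prod N\cc_i$ in place of $B$. Then (A4) holds as well, and Theorem~\ref{thm_cnf} gives elements $\Theta_i\in R[G]$.

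By Theorem~\ref{thm_cnf}(b) and Proposition~\ref{prop_reg}, the product $\Theta_1\cdots\Theta_r$ is non-zero modulo $\mm$. In particular it is non-zero, so there is a character $\chi_1$ of $G$ with $\chi_1(\Theta_i)\neq0$ for all $i$. By Theorem~\ref{thm_cnf}(a), we have $L(\psi_i^+\chi_1,0)\neq0$ for all $i$. Lemma~\ref{lem_descent} for $L_i/L$ now gives
\[
 L(\psi_i\chi_0\chi_1,0)\neq0\qquad(1\leq i\leq r).
\]
The character $\chi=\chi_0\chi_1$ is odd, and its conductor is prime to $B$. Since $B$ is arbitrary, there are infinitely many such characters. To obtain even characters, first twist the $V_i$ by an odd character of conductor prime to $B$.
\end{proof}

\begin{cor}\label{cor_tower}
Let $\psi$ be an algebraic Hecke character of weight $-1$. There are infinitely many Dirichlet characters $\chi$ with the following property. For every prime $p$ at which the CM type of $\psi$ is ordinary, $L(\psi\chi\zeta,0)\neq0$ for all but finitely many finite order characters $\zeta$ of the cyclotomic $\ZZ_p$-extension of $\QQ$.
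\end{cor}

\begin{proof}
Take $\chi$ with $L(\psi\chi,0)\neq0$. By the interpolation theorem of Kings and Sprang \cite{KS}, there is a $p$-adic measure whose integral against $\psi\chi\zeta$ is $L(\psi\chi\zeta,0)$, multiplied by a non-zero period factor, by Gauss sums and by Euler factors. In weight $-1$ these Euler factors are non-zero, because $|\psi\chi(v)|=Nv^{-1/2}$. The bounded power series which gives these integrals as a function of $\zeta$ is therefore non-zero at $\zeta=1$. The measure is defined over a discretely valued field, so the power series has finitely many zeros by the Weierstrass preparation theorem.
\end{proof}

\appendix
\section{The local class}\label{app}
In this appendix all cohomology is continuous. Let $X=\prod_w\Ocal_w$ be a finite product of rings of integers of finite extensions of $\QQ_p$, none of which contains $\mu_p$. Let $n$ be its rank over $\ZZ_p$ and $N$ its norm. The unit group $X^\times$ is the product of $\ZZ_p^n$ and a finite group of order prime to $p$. So $H^n(X^\times,\Fp)$ is a line, and corestriction to it from any open subgroup is an isomorphism.

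Let $P=X\rtimes GL_{\ZZ_p}(X)$ be the group of affine automorphisms of $X$. For a compact open subset $Y\subset X$ put
\[
 \mathcal M(Y)=\Meas(Y,\Fp)\otimes\det .
\]
This is a module for the stabilizer of $Y$ in $P$, and $\mathcal M(X)=\Fp[[X]]\otimes\bigwedge^nX$. The Koszul complex shows that $H^j(X,\Fp[[X]])$ vanishes for $j\neq n$, and that the total mass identifies $H^n(X,\Fp[[X]])$ with the line $H^n(X,\Fp)$. The group $P$ acts on this line by $\det^{-1}$. By the Hochschild--Serre spectral sequence, restriction
\[
 H^n(P,\mathcal M(X))\to H^n(X,\mathcal M(X))
\]
is an isomorphism of lines. Let $\kappa_X$ be a generator of the source.

\begin{lem}\label{lem_shapiro}
Let $Y$ be a coset of an open subgroup $X_1\subset X$, let $P_Y\subset P$ be its stabilizer, and let $\phi\colon X\to Y$ be an affine bijection. The image of $\kappa_X$ in $H^n(P_Y,\mathcal M(Y))$ under restriction of measures is a non-zero multiple of the class obtained by transporting $\kappa_X$ along $\phi$.
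\end{lem}

\begin{proof}
The subgroup $X_1$ is normal in $P_Y$. As above, $H^n(P_Y,\mathcal M(Y))$ injects into the line $H^n(X_1,\mathcal M(Y))$. The transported class is non-zero in this line by definition. The restricted class is non-zero in it by Shapiro's lemma, since the $X$-module $\mathcal M(X)$ is coinduced from the $X_1$-module $\mathcal M(Y)$.
\end{proof}

Let $g\colon X\to\Fp$ be a locally constant function with $g(ux)=N(u)^{-1}g(x)$ for all $u\in X^\times$. Integration of $g$ is an $X^\times$-invariant linear form on $\mathcal M(X)$. It sends $\kappa_X$ to a class $\kappa_X(g)\in H^n(X^\times,\Fp)$.

\begin{prop}\label{prop_local}
Let $g=\prod_wg_w$, where for each $w$ either $g_w=N^{-1}\mathbf 1_{\Ocal_w^\times}$, or $N\equiv1\pmod p$ on $\Ocal_w^\times$ and $g_w=1$. Then $\kappa_X(g)\neq0$.
\end{prop}

\begin{proof}
Suppose first that $g=N^{-1}\mathbf 1_{X^\times}$. Let $\kappa_0\in H^n(P,\Fp\otimes\det)$ be the image of $\kappa_X$ under the total mass. It is represented by a locally constant cocycle. Any $n$ commuting elements of $P$ with determinant $1$ modulo $p$ define a homomorphism $\ZZ^n\to P$. The value of $\kappa_0$ on the fundamental class of $\ZZ^n$ is an alternating sum of values of the cocycle, so it is a locally constant function of these elements. It is non-zero for the translations by a basis $a_1,\dots,a_n$ of $X$.

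Put $Y=1+p^jX$, which is also an open subgroup of $X^\times$, and put $\phi(y)=1+p^jy$. In the coordinate $y$, multiplication by $1+p^ja_i$ is the map
\[
 y\mapsto(1+p^ja_i)\,y+a_i .
\]
These maps commute, and they tend to the translations by the $a_i$ as $j\to\infty$. By Lemma~\ref{lem_shapiro}, for large $j$ integration of $\mathbf 1_Y$ sends $\kappa_X$ to a non-zero class in $H^n(1+p^jX,\Fp)$. The trace of this linear form from $1+p^jX$ to $X^\times$ is integration of $g$. So $\kappa_X(g)$ is the corestriction of a non-zero class, and it is non-zero.

For the general case we use induction on the number of places with $g_w=1$. Let $w$ be such a place. Let $\pi\in X$ be a uniformizer at $w$ and $1$ at the other places. Let $g_\pi$ be the function $g(\pi^{-1}x)$ on $\pi X$, extended by zero. The bijection $x\mapsto\pi x$ commutes with $X^\times$, so Lemma~\ref{lem_shapiro} gives $\kappa_X(g_\pi)=c\,\kappa_X(g)$ for some $c\in\Fp^\times$. The function $g-g_\pi$ is obtained from $g$ by replacing $g_w$ with $N^{-1}\mathbf 1_{\Ocal_w^\times}$. By induction,
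\[
 (1-c)\,\kappa_X(g)=\kappa_X(g-g_\pi)\neq0 .\qedhere
\]
\end{proof}

\end{document}
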